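\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\CONGEST}{\textsf{CONGEST}}

\title{A Transitive Closure Bottleneck for Distributed Reachability:\\
$\Ot(\sqrt n+D)$ Rounds Do Not Suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
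\maketitle

\begin{abstract}
In the \CONGEST{} model, minimum spanning trees, minimum cuts and approximate undirected shortest paths can be computed in $\Ot(\sqrt n+D)$ rounds on $n$-vertex networks of diameter $D$. It is a long-standing question whether directed reachability and exact single-source shortest paths admit the same bound. This is the distributed counterpart of asking for a parallel reachability algorithm with near-linear work and polylogarithmic depth. The known algorithms reach $\Ot(D)$ rounds only for $D\ge n^{2/3}$, where one can afford to broadcast an entire skeleton graph and compute its transitive closure locally.

We answer the question in the negative and show that $n^{2/3}$ is the correct threshold. For every $\alpha\in[1/2,2/3)$ there is $c>0$ such that reachability requires $\Omega(n^{\alpha+c})$ rounds on networks of diameter $\Theta(n^\alpha)$. The bound is unconditional, applies to randomized algorithms that know the network in advance, and extends to exact distances and exact maximum flow in undirected weighted networks. Thus, among running times of the form $n^{\alpha}+D^{1+o(1)}$ for reachability or exact shortest paths, the optimal exponent is $2/3$ rather than $1/2$. As a further consequence, these problems need polynomially many rounds in the Minor-Aggregation model of low-depth parallel computation, even on sparse graphs.
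\end{abstract}

{\small\tableofcontents}
\newpage

\section{Introduction}

Directed reachability can be solved in linear time, and it can be solved in polylogarithmic depth, but no algorithm is known to do both. Low depth has traditionally meant computing all reachable pairs, a difficulty known as the \emph{transitive closure bottleneck}~\cite{KK90}. The main tool against it is the \emph{shortcut}~\cite{UY91,Tho92}, a set of added edges that preserves reachability and reduces the diameter. Shortcuts give near-linear work at depth $n^{1/2+o(1)}$~\cite{Fin18,JLS19}, and at smaller depth on dense graphs~\cite{ABGS26}.

For polylogarithmic depth, Kogan and Parter~\cite{KP26} recently obtained work $\Ot(T^{\omega/2})$, where $T$ is the number of reachable pairs and $\omega$ is the matrix multiplication exponent. This beats the known algorithms for transitive closure, but never drops below the \emph{size} $T$ of the closure. For shortcuts, a cost of $T^{1-o(1)}$ is unavoidable by a construction of Hesse~\cite{Hes03}, and even Steiner vertices cannot bring the size down to almost linear~\cite{BFHHS26}. These lower bounds concern a single technique. They leave open whether an algorithm of some other kind can be both cheap and shallow.

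Distributed computing poses the same question in a model where one can hope to rule out \emph{all} algorithms. In the \CONGEST{} model, on an $n$-vertex network of diameter $D$, the benchmark for global problems is $\sqrt n+D$ rounds. Up to logarithmic factors, this many rounds are necessary for a wide range of problems, including reachability and shortest paths~\cite{PR00,DHK12}. They are sufficient for minimum spanning tree~\cite{KuP98}, minimum cut~\cite{DEMN21} and approximate undirected shortest paths~\cite{BKKL17}, and, up to a factor $n^{o(1)}$, for approximate undirected maximum flow~\cite{GKKLP15}.

Directed reachability and exact single-source shortest paths (SSSP) have not reached this benchmark, and progress on them has closely followed progress in the parallel setting. Following Nanongkai~\cite{Nan14}, Ghaffari and Udwani~\cite{GU15} solved reachability in $\Ot(\sqrt n D^{1/4}+D)$ rounds. A line of work on exact SSSP~\cite{Elk17,FN18,CM20} arrived at the same bound. Parallel shortcut and hopset constructions then gave $\Ot(\sqrt n+D+n^{1/3+o(1)}D^{2/3})$ rounds for reachability~\cite{JLS19}, and $\Ot(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ rounds for both problems~\cite{CFR21,CF23,RHMGZ23}. Each of these bounds is polynomially larger than $\sqrt n+D$ when $D=n^\alpha$ and $1/4<\alpha<2/3$. To the best of our knowledge, no lower bound polynomially above $\sqrt n+D$ was known. We study the question that this literature leaves open.

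\begin{question}\label{q:main}
Can directed reachability and exact SSSP be solved in $\Ot(\sqrt n+D)$ rounds?
\end{question}

Our main result is that they cannot.

\begin{theorem}[Reachability is slower than $\sqrt n+D$]\label{thm:main}
For every constant $\alpha\in[1/2,2/3)$ there is a constant $c>0$ with the following property. For all sufficiently large $n$, there is an $n$-vertex network with $O(n)$ edges, diameter $\Theta(n^\alpha)$ and two terminals, on which every randomized algorithm with error at most $1/3$ needs $\Omega(n^{\alpha+c})$ rounds for each of the following tasks:
\begin{enumerate}
\item[(a)] deciding whether one terminal reaches the other, given an acyclic orientation of the edges;
\item[(b)] computing their exact undirected distance, given integer weights in $[1,n]$;
\item[(c)] computing the exact value of a maximum undirected flow between them, given integer capacities in $[0,n^2]$.
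\end{enumerate}
This holds even if all vertices know the network and the terminals in advance, and messages have $n^c$ bits. One can take $c=\Omega(\eps^4/\log(1/\eps))$, where $\eps=2-3\alpha$.
\end{theorem}

The restriction $\alpha<2/3$ is necessary for (a) and (b). A brute-force reachability algorithm samples $\Ot(n^{1/3})$ hubs, finds the pairs of hubs joined by paths of at most $n^{2/3}$ edges, and broadcasts this skeleton graph, so that every vertex can compute its transitive closure. This takes $\Ot(n^{2/3}+D)$ rounds. Theorem~\ref{thm:main} shows that its additive term cannot be polynomially improved without a polynomial loss in the dependence on $D$.

\begin{corollary}\label{cor:threshold}
Reachability, and exact SSSP with polynomially bounded positive integer weights, can be solved in $\Ot(n^{2/3}+D)$ rounds. For every constant $\alpha<2/3$, neither can be solved in $O(n^\alpha+D^{1+o(1)})$ rounds.
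\end{corollary}

The upper bound is from~\cite{GU15,CM20}, since $\sqrt nD^{1/4}\le n^{2/3}+D$. The lower bound is Theorem~\ref{thm:main} with exponent $\max\{\alpha,1/2\}$.

\smallskip
\noindent\textbf{A Barrier for Low-Depth Parallel Algorithms.}
In a round of the \emph{Minor-Aggregation} model~\cite{ZGYHS22,RGHZL22}, an algorithm contracts any set of edges, and each resulting node aggregates short values over its members and its incident edges. Such steps take near-linear work and polylogarithmic depth, and polylogarithmically many of them suffice for approximate undirected shortest paths~\cite{RGHZL22}. Each step can also be simulated in $\Ot(\sqrt n+D)$ \CONGEST{} rounds~\cite{ZGYHS22,RGHZL22}. Theorem~\ref{thm:main} with $\alpha=1/2$ therefore closes this route to directed and exact problems.

\begin{corollary}
Tasks (a)--(c) need $n^{\Omega(1)}$ rounds in the Minor-Aggregation model, even on graphs with $O(n)$ edges.
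\end{corollary}

\noindent\textbf{Rounds versus Communication.}
The main tool is a lower bound for two parties. In \emph{layered reachability}, a set of $w$ vertices is divided into publicly known layers $V_0=\{s\},V_1,\ldots,V_K=\{t\}$. The arcs from $V_{i-1}$ to $V_i$ are given to Alice for odd $i$ and to Bob for even $i$, and they must decide whether $s$ reaches $t$. Breadth-first search uses $\Ot(w)$ bits and $K$ rounds, while sending a whole input uses $O(w^2)$ bits and one round. We show that a subpolynomial number of rounds forces the quadratic cost.

\begin{theorem}\label{thm:comm}
For every constant $\eps\in(0,1/2]$ there is $\gamma=O(\eps^{-3}\log(1/\eps))$ with the following property. For all sufficiently large $w$, there is a layering of $w$ vertices such that every $r$-round, $C$-bit public-coin protocol for layered reachability with error at most $1/3$ satisfies
\[
C\cdot r^{\gamma}=\Omega(w^{2-\eps}).
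\]
\end{theorem}

This is the quadratic cost that Hesse established for shortcuts, now for arbitrary protocols. The closest earlier bounds come from graph streaming, where passes play the role of rounds. They give superlinear cost for $o(\log w/\log\log w)$ passes~\cite{GO16}, and cost $w^{2-o(1)}$ for two passes~\cite{AR20} and for $o(\sqrt{\log w})$ passes~\cite{CKPSSY21}; see~\cite{HLMT26} for a recent account. A polynomial gap in Theorem~\ref{thm:main} requires a bound that survives polynomially many rounds.

\smallskip
\noindent\textbf{What Remains Open.}
We do not prove a lower bound for the PRAM. Our networks are hard because little information can cross them, and a PRAM has no such restriction. Whether reachability has a PRAM algorithm with almost-linear work and $n^{o(1)}$ depth is therefore not settled here. Also, our constant $c$ is very small, so the exact round complexity for $n^{1/4}<D<n^{2/3}$ remains undetermined.

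\subsection{Preliminaries}\label{sec:prelim}

\noindent\textbf{Models.}
A \CONGEST{} network is a connected undirected graph, and $D$ is its unweighted diameter. In each synchronous round, every vertex may send $\beta$ bits along each incident edge, regardless of orientation; usually $\beta=O(\log n)$. Initially, a vertex knows the orientations, weights or capacities of its incident edges. Local computation is free, and a designated terminal must output the answer.

A round of a two-party protocol is one message. A round of a \emph{query algorithm} reads a set of input bits, possibly empty, chosen on the basis of earlier rounds. Bounds on rounds, bits and queries are worst-case.

\smallskip
\noindent\textbf{Notation.}
We write $[R]=\{0,\ldots,R-1\}$, and $|x|$ for the Euclidean norm. Sections~\ref{sec:query} and~\ref{sec:embed} use a fixed integer $d\ge3$ and the constants
\begin{gather*}
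\rho=(54d)^d,\qquad \Lambda=[\rho]^d,\qquad P=|\Lambda|=\rho^d,\qquad Q=6d\rho,\\
\lambda=1+\frac1d,\qquad a=2-\frac1\lambda,\qquad \gamma=\frac{\ln P}{\ln\lambda}.
\end{gather*}
Note that $\lambda^\gamma=P$, that $9Q=\rho^{1+1/d}$, and that $\gamma\le(d+1)d^2\ln(54d)$.

The proof of Theorem~\ref{thm:main} uses one external result, a round-preserving lifting theorem. We state it for the inner product gadget. For $X,Y\in(\{0,1\}^\kappa)^N$, let $\IP(X,Y)\in\{0,1\}^N$ have coordinates $\langle X_e,Y_e\rangle \bmod 2$.

\begin{theorem}[{\cite[Theorem 5.1]{CFKMP21}}]\label{thm:lift}
There is an absolute constant $c_0$ such that the following holds for $N\ge2$ and $\kappa=\lceil c_0\log N\rceil$. Let $\Pi$ be an $r$-round public-coin protocol on inputs $X,Y\in(\{0,1\}^\kappa)^N$ that uses $C\le2\kappa N$ bits. Then there is a randomized $r$-round query algorithm with $O(C/\kappa+1)$ queries whose output on each $z\in\{0,1\}^N$ is within statistical distance $2^{-\Omega(\kappa)}$ of the transcript of $\Pi$ on a uniformly random $(X,Y)\in\IP^{-1}(z)$.
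\end{theorem}

\subsection{Our Approach}

\subsubsection{A Search That Resists Parallel Evaluation}
We start from the recursive formula
\[
\val(I)=\bigvee_{b\in\Lambda}\Big(\val(A_b)\wedge\bigvee_{y\in\Lambda}\val(B_{b,y})\Big),
\]
with the promise that at most one $A_b$ is true. After $L$ levels it has about $P^{2L}$ leaves. An adaptive algorithm first finds the true $A_b$, and then evaluates only the $P$ relevant subformulas $B_{b,y}$. It reads $(2P)^L$ leaves in $2^L$ rounds. An algorithm that does not wait for $b$ at some level pays an extra factor of about $P$ there. Section~\ref{sec:query} shows that $2^{o(L)}$ rounds force almost $P^{2L}$ queries. The proof gives each query a price that depends on its round, and bounds the success probability by the expected total price. Because this bound is linear, it can be summed over parallel subformulas.

\subsubsection{Encoding the Search in a Dense Graph}
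We need a graph with roughly $P^L$ vertices, so each leaf must correspond to a \emph{pair} of vertices. A path then cannot store its choices $b$ in the current vertex. Instead, it stores them in its \emph{direction}. A vertex has a position $x\in\Z^d$ and a height, and a move by $\Delta$ raises the height by at least $|\Delta|^2$. By convexity, a path with no height to spare keeps a constant direction. This is the argument of Behrend~\cite{Beh46}, which also underlies the graphs of Hesse~\cite{Hes03}.

Convexity alone is not enough, because a path that enters with one value of $b$ and leaves with another can \emph{gain} height budget. We deal with this in two steps. First, we evaluate $A_b$ both before and after the subformulas $B_{b,y}$, so the promise forces the two values to agree. Guarding a layer from both sides is the idea behind the constructions of~\cite{AR20,CKPSSY21}, where each guard adds one pass. Here the guarded object is a full recursive instance, so each level can multiply the number of rounds.

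Second, after each of these three stages we \emph{round the height up} to a coarser scale. Rounding erases every gain from switching, and turns the unit penalty for a false subformula into a full unit at the coarser scale. All levels can then share the same coordinates. Each level multiplies the number of vertices by only $P^{1+O(1/d)}$, which is why we obtain polynomially many rounds.

\subsubsection{From Rounds to Latency}
Finally, we stretch each of the $w$ vertices into a path of length about $n/w$, with Alice's arcs at one end and Bob's at the other. We add one \emph{highway} of about $D$ edges. The long paths are too slow to be useful, so the highway acts as a two-party channel with small bandwidth and latency about $D$. This follows the networks of~\cite{PR00,DHK12} and the round-sensitive simulation of Nanongkai, Das Sarma and Pandurangan~\cite{NDP11}. An algorithm with time close to $D$ can take $w\approx n/D$ and yields a protocol with few rounds and about $D$ bits. Theorem~\ref{thm:comm} then demands roughly $D\ge(n/D)^2$, that is, $D\ge n^{2/3}$.

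\section{Nested Search in Few Rounds}\label{sec:query}

\begin{definition}[Nested Search]
A level-$0$ instance is a single bit. It is valid, and its value is that bit. A level-$j$ instance $I$ consists of $P+P^2$ \emph{children}, which are level-$(j-1)$ instances $A_b$ and $B_{b,y}$ for $b,y\in\Lambda$. Its value is $1$ if and only if $\val(A_b)=\val(B_{b,y})=1$ for some $b,y$. It is \emph{valid} if all its children are valid and at most one $A_b$ has value $1$.
\end{definition}

We identify a level-$j$ instance with its string of $(P+P^2)^j$ bits.

\begin{theorem}\label{thm:query}
Suppose a randomized algorithm with $r$ rounds and $q$ queries computes the value of every valid level-$L$ instance with error at most $2/5$. Then $q\cdot r^\gamma\ge\frac15P^{(2-2/d)L}$.
\end{theorem}

\paragraph{The Hard Distribution.}
We define a distribution $\mu_j$ on pairs $(z,\chi)$, where $z$ is a level-$j$ instance and $\chi$, the \emph{key}, is a position in $z$. For $j=0$, the instance is the bit $0$ and the key is its only position. For $j\ge1$:
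\begin{enumerate}
\item Independently draw $(z^J,\chi^J)\sim\mu_{j-1}$ for every child $J$. Let $z^\circ$ be the concatenation of the strings $z^J$.
\item Independently draw uniform $b^*,y^*\in\Lambda$.
\item Obtain $z$ from $z^\circ$ by flipping the key of $A_{b^*}$. Let $\chi$ be the key of $B_{b^*,y^*}$.
\end{enumerate}

\begin{observation}\label{obs:key}
The instance $z$ is valid and has value $0$. Flipping position $\chi$ gives a valid instance of value $1$.
\end{observation}
\begin{proof}
By induction, all children are valid, and $A_{b^*}$ is the only child of $z$ with value $1$. Flipping $\chi$ keeps $B_{b^*,y^*}$ valid and changes its value to $1$.
\end{proof}

The next lemma bounds the probability of reading the key.

\begin{lemma}\label{lem:price}
Let $v_1,\ldots,v_r>0$ satisfy $\sum_iv_i\le a^j$. Run an $r$-round query algorithm on $z$, where $(z,\chi)\sim\mu_j$ is independent of the algorithm's coins. Let $q_i$ be the number of queries in round $i$. Then
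\[
\Pr[\chi\text{ is queried}]\le\Big(\frac7P\Big)^{j}\,\E\Big[\sum_{i=1}^r v_i^{-\gamma}q_i\Big].
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
The runs on the two instances of Observation~\ref{obs:key} are identical unless the run on $z$ queries $\chi$. Hence $\chi$ is queried with probability at least $1/5$. Lemma~\ref{lem:price} with $v_i=a^L/r$ gives
\[
\frac15\le\Big(\frac{7}{Pa^\gamma}\Big)^Lq\,r^\gamma.
\]
By Bernoulli's inequality, $\lambda^{1-1/d}\le1+\frac1d(1-\frac1d)\le1+\frac1{d+1}=a$, so $a^\gamma\ge P^{1-1/d}$. Also $7\le\rho=P^{1/d}$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:price}]
We use induction on $j$. For $j=0$ we have $v_i^{-\gamma}\ge1$, and the claim is Markov's inequality. The case $r=0$ is trivial. Let $j,r\ge1$. By averaging over its coins, assume that the algorithm is deterministic. Charge
\[
p_i=\frac1P\Big(\frac7P\Big)^{j-1}v_i^{-\gamma}
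\]
for every query in round $i$, and let $W$ be the total cost of the run on $z$, which we call the \emph{real run}. We must show that $\Pr[\chi\text{ is queried}]\le7\,\E[W]$.

\smallskip
\noindent\textbf{Two uses of the induction hypothesis.}
Let $\tau$ be the least index with $v_1+\cdots+v_\tau>a^{j-1}$, or $\tau=r$ if there is none. Fix a child $J$. Consider any $r$-round algorithm that accesses $z^J$ by queries and may depend arbitrarily on the pairs drawn for the other children. Write $\cost_J(\cdot)$ for the cost of its queries to $J$ in a given range of rounds. Since $\sum_{i<\tau}v_i\le a^{j-1}$, the induction hypothesis gives
\begin{equation}\label{eq:early}
\Pr[\chi^J\text{ is queried before round }\tau]\le P\,\E[\cost_J(<\tau)].
\end{equation}
Next, put $v_i'=v_i/\lambda$ for $i\le\tau$, and $v'_i=v_i$ for $i>\tau$. Then $\sum_iv_i'\le a^{j-1}$. This is clear if $\sum_iv_i\le a^{j-1}$, and otherwise
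\[
\sum_iv'_i\le a^j-\Big(1-\frac1\lambda\Big)a^{j-1}=a^{j-1}.
\]
Since $\lambda^\gamma=P$, the induction hypothesis for the sequence $v'$ gives
\begin{equation}\label{eq:late}
\Pr[\chi^J\text{ is queried}]\le P^2\,\E[\cost_J(\le\tau)]+P\,\E[\cost_J(>\tau)].
\end{equation}

\noindent\textbf{The dry run.}
The \emph{dry run} executes the first $\tau$ rounds of the algorithm on $z^\circ$, except that it stops just before any round that would bring its total cost above $1/2$. Let $\mathcal S$ be the event that it stops in this way. Let $M=1/2$ if $\mathcal S$ occurs, and otherwise let $M$ be the cost of the dry run. Thus $M\le1/2$, and the dry run costs at most $M$. The dry run does not depend on $b^*$ or $y^*$.

Let $\mathcal F_b$ be the event that the dry run queries the key of $A_b$ before round $\tau$, and let $\mathcal F=\mathcal F_{b^*}$. By~\eqref{eq:early},
\[
\Pr[\mathcal F]=\frac1P\sum_b\Pr[\mathcal F_b]\le\E[M].
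\]
The strings $z$ and $z^\circ$ differ only at the key of $A_{b^*}$. So if $\mathcal F$ fails, the algorithm chooses the same queries on both strings up to and including round $\tau$, or the stopping round if $\mathcal S$ occurs. In either case $W\ge M$. Therefore $\E[M]\le\E[W]+\frac12\Pr[\mathcal F]\le\E[W]+\frac12\E[M]$, and
\begin{equation}\label{eq:F}
\Pr[\mathcal F]\le\E[M]\le2\,\E[W].
\end{equation}
Moreover, $W>1/2$ whenever $\mathcal S$ occurs and $\mathcal F$ fails, so
\begin{equation}\label{eq:S}
\Pr[\mathcal S\wedge\neg\mathcal F]\le2\,\E[W].
\end{equation}

\noindent\textbf{The remaining case.}
For $b\in\Lambda$, let $z^{(b)}$ be $z^\circ$ with the key of $A_b$ flipped, and let $W_b$ be the cost of the run on $z^{(b)}$. Then $\E[W]=\frac1P\sum_b\E[W_b]$. Define a procedure $\mathcal A_b$ as follows. It performs the dry run, and if neither $\mathcal S$ nor $\mathcal F_b$ occurs, it continues with rounds $\tau+1,\ldots,r$ of the run on $z^{(b)}$.

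For each $y$, the procedure $\mathcal A_b$ is an algorithm to which~\eqref{eq:late} applies with $J=B_{b,y}$, because it may depend on the key of $A_b$. If $b^*=b$ and both $\mathcal F$ and $\mathcal S$ fail, it makes exactly the queries of the real run. Hence
\begin{align*}
\Pr[\chi\text{ is queried}\wedge\neg\mathcal F\wedge\neg\mathcal S]
&\le\frac1{P^2}\sum_{b,y}\Pr[\mathcal A_b\text{ queries the key of }B_{b,y}]\\
&\le\E[M]+\frac1P\sum_b\E[W_b]\;\le\;3\,\E[W].
\end{align*}
The second inequality is~\eqref{eq:late}. In rounds up to $\tau$, all procedures $\mathcal A_b$ perform the same dry run, whose costs in the different children sum to at most $M$. In later rounds, $\mathcal A_b$ spends at most $W_b$. Adding~\eqref{eq:F} and~\eqref{eq:S} gives the bound $7\,\E[W]$.
\end{proof}

\section{From Nested Search to Layered Reachability}\label{sec:embed}

In this section we prove Theorem~\ref{thm:comm}. The graph is assembled from pieces of the following kind.

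\begin{definition}[Blocks]
A \emph{block} of type $(R,H)$ with label set $\Sigma$ is a layered digraph whose first and last layers are copies of $[R]^d\times[H]\times\Sigma$, and which is \emph{sound}: whenever $(x,h,\sigma)$ in the first layer reaches $(x',h',\sigma')$ in the last layer,
\[
h'\ge h+|x'-x|^2.
\]
The connection is \emph{tight} if equality holds. We call $x$ the position and $h$ the height. A block with a single label is \emph{unlabeled}, and we then omit the label. An unlabeled block \emph{computes} $f\colon[R]^d\times[R]^d\to\{0,1\}$ if, for all $x,x'\in[R]^d$ and $h,h'\in[H]$ with $h'=h+|x'-x|^2$, the vertex $(x,h)$ reaches $(x',h')$ exactly when $f(x,x')=1$.
\end{definition}

\subsection{Two Operations on Blocks}

\paragraph{Series Composition.}
Let $\Gamma_1,\ldots,\Gamma_k$ be blocks of type $(kR,kH)$ with label set $\Sigma$, and let $\Sigma_{\rm in},\Sigma_{\rm out}\subseteq\Sigma$. Identify the last layer of each $\Gamma_i$ with the first layer of $\Gamma_{i+1}$. Add a new first layer $[R]^d\times[H]$, with arcs $(x,h)\to(kx,kh,\sigma)$ for $\sigma\in\Sigma_{\rm in}$. Add a new last layer $[R]^d\times[H]$, with arcs $(kx',g,\sigma)\to(x',h')$ for $\sigma\in\Sigma_{\rm out}$ and $g\le kh'$. The \emph{waypoints} of a pair $(x,x')$ are
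\[
x_i=(k-i)x+ix'\in[kR]^d,\qquad i=0,\ldots,k.
\]
For each $i\ge1$, the pair $(x_{i-1},x_i)$ determines $(x,x')$.

\begin{lemma}\label{lem:series}
The series composition is an unlabeled block of type $(R,H)$. Let $h,h'\in[H]$ satisfy $h'=h+|x'-x|^2$, and put $h_i=kh+i|x'-x|^2$. Then $(x,h)$ reaches $(x',h')$ if and only if there are labels $\sigma_0,\ldots,\sigma_k$, with $\sigma_0\in\Sigma_{\rm in}$ and $\sigma_k\in\Sigma_{\rm out}$, such that each $\Gamma_i$ connects $(x_{i-1},h_{i-1},\sigma_{i-1})$ to $(x_i,h_i,\sigma_i)$. All these connections are tight.
\end{lemma}
\begin{proof}
Put $\Delta=x'-x$. Any path from $(x,h)$ to a last-layer vertex $(x',h')$ crosses the blocks with displacements $\delta_1,\ldots,\delta_k$ that sum to $k\Delta$. By soundness,
\[
kh'\ge kh+\sum_i|\delta_i|^2=k(h+|\Delta|^2)+\sum_i|\delta_i-\Delta|^2.
\]
So the composition is sound. If $h'=h+|\Delta|^2$, then every $\delta_i$ equals $\Delta$ and every crossing is tight. The converse is immediate, since $0\le h_i\le kh'<kH$.
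\end{proof}

\paragraph{Test and Search Stages.}
Put $U=3Q^2$. Let $\Gamma$ be an unlabeled block of type $(3QR,UH)$ that computes a function $F$. We wrap it in two different ways.

\begin{framed}
\begin{center}\textbf{The Stages $\Test(\Gamma)$ and $\Search(\Gamma)$}\end{center}
Add to $\Gamma$ a new first layer and a new last layer, each a copy of $[R]^d\times[H]\times\Lambda$. The allowed offsets $u,u'$ and the corrections $\varphi,\psi$ are as follows.
\begin{center}
\begin{tabular}{l|llll}
 & $u$ & $u'$ & $\varphi(b,u)$ & $\psi(b',u')$\\\hline
$\Test$ & $u=b$ & $u'=b'$ & $-|u|^2$ & $-|u'|^2$\\
$\Search$ & $u\in\Lambda$ & $u'\in[2\rho]^d$ & $-|u|^2+2\langle b,u\rangle$ & $-|u'|^2-2\langle b',u'\rangle+|b'|^2$
\end{tabular}
\end{center}
\begin{enumerate}
\item \emph{Entry arcs.} For every $\theta\in\Z^d$ and allowed $u$, join $(x,h,b)$ to the first-layer vertex $(p,g)$ of $\Gamma$, if it exists, where
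\[
p=3Qx+Q\theta+u,\qquad g=Uh+|Q\theta+u|^2+\varphi(b,u).
\]
\item \emph{Exit arcs.} For every $\theta'\in\Z^d$ and allowed $u'$, join the last-layer vertex $(p',g')$ of $\Gamma$ to $(x',h',b')$ whenever
\[
p'=3Qx'-Q\theta'+u',\qquad g'+|Q\theta'-u'|^2+\psi(b',u')\le Uh'.
\]
\end{enumerate}
\end{framed}

The inequality in the exit arcs performs the rounding.

\begin{lemma}\label{lem:stage}
Both stages are blocks of type $(R,H)$ with label set $\Lambda$. Let $h,h'\in[H]$ satisfy $h'=h+|x'-x|^2$, and put
\[
p(u)=Q(2x+x')+u,\qquad p'(u')=Q(x+2x')+u'.
\]
\begin{enumerate}
\item[(T)] $\Test(\Gamma)$ connects $(x,h,b)$ to $(x',h',b')$ if and only if $b=b'$ and $F(p(b),p'(b))=1$.
\item[(S)] $\Search(\Gamma)$ connects $(x,h,b)$ to $(x',h',b)$ if and only if $F(p(y),p'(y+b))=1$ for some $y\in\Lambda$.
\end{enumerate}
\end{lemma}

The lemma says nothing about tight connections of $\Search(\Gamma)$ between different labels.

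\begin{proof}
\textbf{Soundness.}
Consider any path from $(x,h,b)$ to $(x',h',b')$ through $(p,g)$ and $(p',g')$, and put $\Delta=x'-x$. The displacements
\[
\delta_1=Q\theta+u,\qquad\delta_2=p'-p,\qquad\delta_3=Q\theta'-u'
\]
sum to $3Q\Delta$. Let $\xi=g'-g-|\delta_2|^2$. Then $\xi\ge0$, and $\xi=0$ implies $F(p,p')=1$. The definitions of the arcs give $Uh'\ge Uh+\sum_i|\delta_i|^2+\varphi+\psi+\xi$. Equivalently,
\begin{equation}\label{eq:excess}
U\big(h'-h-|\Delta|^2\big)\ge \mathcal E:=\sum_{i=1}^3|\delta_i-Q\Delta|^2+\varphi+\psi+\xi.
\end{equation}
In both stages, $\varphi\ge-d\rho^2$ and $\psi\ge-8d\rho^2$. Hence $\mathcal E\ge-9d\rho^2>-U$. The integer $h'-h-|\Delta|^2$ is thus greater than $-1$, which proves soundness.

\smallskip
\noindent\textbf{Tight paths.}
If the path is tight, then $\mathcal E\le0$. Suppose that $\theta\ne\Delta$ or $\theta'\ne\Delta$. Then some coordinate of $\delta_1-Q\Delta$ or $\delta_3-Q\Delta$ has absolute value at least $Q-2\rho\ge4d\rho$. This gives $\mathcal E\ge16d^2\rho^2-9d\rho^2>0$, a contradiction.

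So $\theta=\theta'=\Delta$, which means $p=p(u)$ and $p'=p'(u')$. The three vectors $\delta_i-Q\Delta$ are now $u$, $u'-u$ and $-u'$. Substituting $\varphi$ and $\psi$ yields
\begin{equation}\label{eq:tight}
\mathcal E=\begin{cases}|b'-b|^2+\xi&\text{in }\Test(\Gamma),\\
|u'-u-b|^2+\xi&\text{in }\Search(\Gamma),\text{ when }b'=b.\end{cases}
\end{equation}
Both terms must vanish. This proves the ``only if'' parts of (T) and (S).

\smallskip
\noindent\textbf{Existence of paths.}
For the converse, take $\theta=\theta'=\Delta$. Take $(u,u')=(b,b)$ in the test stage, and $(u,u')=(y,y+b)$ in the search stage. Define $g$ by the entry arc, and let $g'=g+|p'-p|^2$. Then $\mathcal E=0$ by~\eqref{eq:tight}, so the exit inequality holds with equality.

It remains to check that $(p,g)$ and $(p',g')$ are vertices of $\Gamma$. The positions lie in $[3QR]^d$, because the offsets lie in $[Q]^d$. Since $\Delta$ is integral and the offsets have coordinates at most $Q/2$, we have
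\[
|Q\Delta+u|^2\ge|u|^2\qquad\text{and}\qquad|Q\Delta-u'|^2\ge|u'|^2.
\]
The first inequality gives $g\ge0$. The second gives $g'\le Uh'+2\langle b,u'\rangle\le Uh'+4d\rho^2<UH$. Finally $g\le g'$. As $F(p,p')=1$, the block $\Gamma$ connects $(p,g)$ to $(p',g')$.
\end{proof}

\subsection{The Recursive Construction}

Fix $L$, let $N=(P+P^2)^L$, and let $\kappa$ be as in Theorem~\ref{thm:lift}. Alice holds $X$ and Bob holds $Y$, and we view $z=\IP(X,Y)$ as a level-$L$ instance. A \emph{level-$j$ table} on $[R]^d$ assigns, to some of the pairs $(x,x')\in[R]^d\times[R]^d$, a level-$j$ node of the recursion tree. The assignment does not depend on $X$ or $Y$. The \emph{function of the table} maps an assigned pair to the value of that node's sub-instance of $z$, and maps every other pair to $0$.

\begin{lemma}\label{lem:recursion}
For all $R,H\ge1$ and every level-$j$ table on $[R]^d$, there is an unlabeled block of type $(R,H)$ with the following properties.
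\begin{enumerate}
\item If $z$ is valid, the block computes the function of the table.
\item Its vertex set is independent of $X$ and $Y$. Each layer of arcs has a fixed owner, Alice or Bob, and is determined by that player's input.
\item It has at most $3^j(2\kappa+6)-4$ layers of arcs, and each layer of vertices has size at most $4(2\kappa)^{d+1}\big((9Q)^d\cdot9Q^2\big)^jR^dH$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct the block and verify the properties for valid $z$; the same construction defines the graph for all inputs.

\smallskip
\noindent\textbf{Level $0$.}
An assigned pair carries a bit $z_e=\langle X_e,Y_e\rangle\bmod2$. This bit is computed by a branching program with state set $\Sigma=\{0,1\}^2$ and $k=2\kappa$ steps. For $i=1,\ldots,\kappa$, step $2i-1$ has the transitions $(\pi,0)\to(\pi,X_{e,i})$, and step $2i$ has the transitions $(\pi,\nu)\to(\pi\oplus\nu Y_{e,i},0)$. The program leads from $(0,0)$ to $(1,0)$ exactly when $z_e=1$.

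For $i=1,\ldots,k$, let $\Gamma_i$ be a block of type $(kR,kH)$ with a single layer of arcs. For every assigned pair $(x,x')$, with waypoints $x_0,\ldots,x_k$, and every transition $\sigma\to\sigma'$ in step $i$ of its program, $\Gamma_i$ contains all arcs
\[
(x_{i-1},g,\sigma)\to(x_i,\,g+|x'-x|^2,\,\sigma')
\]
whose heights lie in $[kH]$. Each $\Gamma_i$ is sound and depends on only one player's input. The arcs of $\Gamma_i$ from position $x_{i-1}$ to position $x_i$ come only from the pair $(x,x')$. By Lemma~\ref{lem:series}, the series composition with $\Sigma_{\rm in}=\{(0,0)\}$ and $\Sigma_{\rm out}=\{(1,0)\}$ computes the function of the table. It has $2\kappa+2$ layers of arcs and the stated width.

\smallskip
\noindent\textbf{Level $j\ge1$.}
For a pair $(x,x')$, let $x_0,\ldots,x_3\in[3R]^d$ be its waypoints for $k=3$. For $i=1,2,3$, put
\[
p_i(u)=Q(2x_{i-1}+x_i)+u,\qquad p'_i(u')=Q(x_{i-1}+2x_i)+u'.
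\]
For fixed $i$ and offsets in $[Q]^d$, the pair $(p_i(u),p_i'(u'))$ determines $(x,x',u,u')$. Indeed, the offsets are the remainders modulo $Q$, and the quotients determine $x_{i-1}$ and $x_i$.

We can therefore define three level-$(j-1)$ tables on $[9QR]^d$ without conflicts. Suppose $(x,x')$ is assigned a node with children $A_b$ and $B_{b,y}$. Then:
\begin{itemize}
\item for $i\in\{1,3\}$, table $i$ assigns $A_b$ to the pair $(p_i(b),p'_i(b))$;
\item table $2$ assigns $B_{b,y}$ to the pair $(p_2(y),p_2'(y+b))$.
\end{itemize}
By induction, these tables have blocks $\Gamma_1,\Gamma_2,\Gamma_3$ of type $(9QR,9Q^2H)$. Hence
\[
\Test(\Gamma_1),\qquad\Search(\Gamma_2),\qquad\Test(\Gamma_3)
\]
are blocks of type $(3R,3H)$. Our block is their series composition, with $\Sigma_{\rm in}=\Sigma_{\rm out}=\Lambda$.

Consider a tight connection from position $x$ to position $x'$, with labels $\sigma_0,\ldots,\sigma_3$ as in Lemma~\ref{lem:series}. By (T), the pair $(x,x')$ is assigned, $\sigma_0=\sigma_1=b$ for some $b$ with $\val(A_b)=1$, and $\sigma_2=\sigma_3=b'$ for some $b'$ with $\val(A_{b'})=1$. Validity forces $b=b'$. Now (S) applies to the middle stage, and gives $y$ with $\val(B_{b,y})=1$. So the assigned node has value $1$. Conversely, if $\val(A_b)=\val(B_{b,y})=1$, then (T), (S) and Lemma~\ref{lem:series} give a tight connection with all four labels equal to $b$.

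The new arcs do not depend on the inputs, and we give them to Alice. If each $\Gamma_i$ has $K$ layers of arcs, the composition has $3K+8$, which matches the stated bound. Each new layer of vertices has size at most $(3R)^d\cdot3H\cdot\rho^d\le(9QR)^d\cdot9Q^2H$, so the bound on the width follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Let $d=\lceil10/\eps\rceil$, so that $\gamma=O(\eps^{-3}\log(1/\eps))$. Apply Lemma~\ref{lem:recursion} with $j=L$ and $R=H=1$, assigning the root to the only pair. The first and last layers are single vertices $s$ and $t$. For valid $z$, the vertex $s$ reaches $t$ if and only if $\val(z)=1$.

Insert copies of vertex layers, joined to the originals by identity matchings, so that the owners alternate, starting with Alice. This increases the size by at most a constant factor. Since $\kappa=O(L)$ for fixed $d$, the number of vertices is at most
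\[
O(\kappa^{d+2})\cdot(9Q)^{(d+2)L}=O(L^{d+2})\cdot P^{(1+1/d)(1+2/d)L}\le P^{(1+4/d)L}
\]
for large $L$. Given $w$, take the largest $L$ with $P^{(1+4/d)L}\le w$, and pad $V_1$ with isolated vertices.

Consider an $r$-round, $C$-bit protocol for this layering. Adding at most one round and one bit, we may assume that the answer appears in the transcript. If $C>2\kappa N$, then $C\ge P^{2L}$. Otherwise, Theorem~\ref{thm:lift} gives an $r$-round algorithm with $O(C)$ queries that evaluates every valid level-$L$ instance with error $1/3+o(1)$, and Theorem~\ref{thm:query} applies. In both cases,
\[
C\,r^\gamma=\Omega\big(P^{(2-2/d)L}\big)=\Omega\big(w^{(2-2/d)/(1+4/d)}\big)=\Omega\big(w^{2-10/d}\big).
\]
Since $10/d\le\eps$, the theorem follows.
\end{proof}

\section{The Distributed Lower Bound}\label{sec:congest}

In this section we prove Theorem~\ref{thm:main}. Let $\eps=2-3\alpha\in(0,1/2]$, let $\gamma$ be given by Theorem~\ref{thm:comm}, and set
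\[
c=\frac{\eps}{3(\gamma+4)},\qquad k=\lceil n^c\rceil,\qquad D_0=\lceil n^\alpha\rceil,\qquad\ell=kD_0,\qquad w=\Big\lfloor\frac n{4\ell}\Big\rfloor.
\]
Let $V=V_0\cup\cdots\cup V_K$ be the layering of $w$ vertices from Theorem~\ref{thm:comm}.

\begin{framed}
\begin{center}\textbf{The Network}\end{center}
Every vertex belongs to one of the \emph{columns} $0,\ldots,\ell$.
\begin{enumerate}
\item For each $v\in V$ there is a \emph{wire}: a path $v^0,\ldots,v^\ell$, with $v^j$ in column $j$.
\item For each pair $\{u,v\}\subseteq V$ and each $j\in\{0,\ell\}$ there is a \emph{link}: a two-edge path from $u^j$ to $v^j$ through a new vertex in column $j$.
\item The \emph{highway} is a path $g_0,\ldots,g_{D_0}$, with $g_i$ in column $ik$. A \emph{spoke} joins $g_i$ to $v^{ik}$ for every $v\in V$.
\item Pendant vertices in column $0$, attached to $g_0$, bring the number of vertices to $n$.
\end{enumerate}
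\end{framed}

Since $\ell\ge\sqrt n$, we have $w\le\sqrt n/4$. The first three items therefore use at most $2w\ell+w^2+D_0+1\le n$ vertices, and the network has $O(n)$ edges. An edge spans at most $k$ columns, so the diameter is at least $D_0$. Every vertex is within distance $k/2+2$ of the highway, so the diameter is at most $D_0+k+4$. Hence $D=\Theta(n^\alpha)$.

For $v\in V_i$ with $i$ odd, call $v^0$ the \emph{entry} and $v^\ell$ the \emph{exit} of its wire. For $i$ even, interchange the two names. For each arc $(u,v)$ of Alice, the exit of $u$ and the entry of $v$ both lie in column $0$. For Bob's arcs, both lie in column $\ell$. We say that the arc \emph{uses} the link between these two vertices. The terminals are the entry $s^*$ of $s$ and the exit $t^*$ of $t$.

\begin{lemma}\label{lem:tasks}
For each of the tasks (a)--(c), an instance of layered reachability can be encoded so that the links in column $0$ depend only on Alice's arcs, the links in column $\ell$ depend only on Bob's arcs, and all other inputs are fixed. The answer to the task, together with the total number $m$ of arcs, determines whether $s$ reaches $t$.
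\end{lemma}
\begin{proof}
\textbf{(a) Reachability.}
Orient each wire from its entry to its exit, and each used link in the direction of its arc. Orient both edges of an unused link toward its middle vertex. Orient spokes and pendant edges toward the highway, and the highway from $g_0$ to $g_{D_0}$. This orientation is acyclic, and no directed path leaves the highway. Thus $s^*$ reaches $t^*$ if and only if $s$ reaches $t$.

\smallskip
\noindent\textbf{(b) Distance.}
Give weight $1$ to the edges of wires and used links, and weight $n$ to all other edges. For $v\in V_i$, give level $i(\ell+2)+j$ to the vertex of its wire that is $j$ steps from the entry. Give level $i(\ell+2)-1$ to the middle vertex of each used link into $V_i$. Every unit-weight edge joins consecutive levels. The terminals have levels $0$ and $Z=K(\ell+2)+\ell$, and $Z<w(\ell+2)\le n$. Their distance is therefore at least $Z$. Equality holds exactly when some unit-weight path increases its level at every step, that is, when $s$ reaches $t$.

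\smallskip
\noindent\textbf{(c) Maximum flow.}
We use a standard reduction from directed to undirected cuts; see~\cite{Mad11}. Give capacity $n^2$ to wire edges, and start all other capacities at $0$. For each arc $(u,v)$, its owner adds $1$ to the capacities of the links $\{s,v\}$, $\{u,v\}$ and $\{u,t\}$ in their own column, counting repetitions. Both edges of a link have the same capacity.

The link capacities sum to $3m<n^2$, so a minimum cut splits no wire. It thus corresponds to a set $S\subseteq V$ with $s\in S$ and $t\notin S$. An arc $(u,v)$ contributes $3$ to the cut if $u\in S$ and $v\notin S$, and contributes $1$ in each of the other three cases. Hence the maximum flow has value $m$ if $s$ does not reach $t$, and at least $m+2$ if it does.
\end{proof}

The next lemma is a version, for our network, of the simulation in~\cite{NDP11}.

\begin{lemma}\label{lem:simulation}
Consider a distributed algorithm with $\beta$-bit messages that runs for $\tau\le\ell/4$ rounds on inputs as in Lemma~\ref{lem:tasks}. Alice and Bob can compute the final states of columns $0$ and $\ell$, respectively, by a public-coin protocol with $O(k)$ rounds and $O(\ell\beta)$ bits.
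\end{lemma}
\begin{proof}
The public coins supply the random bits of all vertices. We simulate the algorithm in \emph{phases} of $\lfloor D_0/4\rfloor$ rounds, with a possibly shorter last phase. We maintain the following invariant: for each simulated round $j$, Alice knows the states after round $j$ of all columns up to $\ell-1-j$, and Bob knows those of all columns from $1+j$ on. This holds for $j=0$, because the players' inputs affect only columns $0$ and $\ell$.

To advance from round $j$ to round $j+1$, Alice needs all messages sent to columns up to $\ell-2-j$. She can compute those whose senders lie in columns up to $\ell-1-j$. Only highway edges span more than one column, so she is missing at most one message. Its sender is a highway vertex $g$ in a column of index at least $\ell-j\ge3\ell/4$.

Suppose the current phase began after round $j_0$. The state of $g$ after round $j$ is determined by the states after round $j_0$ of the vertices within distance $j-j_0<D_0/4$ of $g$. These vertices lie in columns of index greater than
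\[
\frac{3\ell}4-\frac{kD_0}4=\frac\ell2\ge1+j_0.
\]
Bob knows all these states at the start of the phase. He can therefore compute every message that Alice will be missing during the phase, and send them together. Symmetrically, Alice sends Bob all his missing messages at the start of the phase.

Each phase takes two messages. There are $O(1+\tau/D_0)=O(k)$ phases, and each simulated round costs $O(\beta)$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose an algorithm with $\beta\le n^c$ solves one of the tasks in at most $\ell/4$ rounds, with error at most $1/3$. Alice and Bob encode their instance by Lemma~\ref{lem:tasks} and run the simulation of Lemma~\ref{lem:simulation}. Both terminals lie in columns $0$ or $\ell$, so one of the players learns the output. They then exchange this output and their numbers of arcs, using $O(\log n)$ bits.

This solves layered reachability with $r=O(n^c)$ rounds and $C=O(n^{\alpha+2c})$ bits. Hence
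\[
C\,r^\gamma=O\big(n^{\alpha+(\gamma+2)c}\big).
\]
On the other hand, $w=\Theta(n^{1-\alpha-c})$ and $1-\alpha-c\le1/2$. Since $2-2\alpha=\alpha+\eps$, Theorem~\ref{thm:comm} gives
\[
C\,r^\gamma=\Omega(w^{2-\eps})=\Omega\big(n^{2-2\alpha-2c-\eps/2}\big)=\Omega\big(n^{\alpha+\eps/2-2c}\big).
\]
As $(\gamma+4)c=\eps/3<\eps/2$, these bounds contradict each other for large $n$. The algorithm therefore needs more than $\ell/4\ge n^{\alpha+c}/4$ rounds. Finally, $c=\Theta(\eps/\gamma)=\Omega(\eps^4/\log(1/\eps))$.
\end{proof}

\end{document}
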